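\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,tikz-cd,hyperref}

\newcommand{\mc}{\mathcal}
\newcommand{\unit}{\mathbf 1}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\bS}{\mathbb S}
\newcommand{\MM}{\mathfrak M}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\Spc}{Spc}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Locid}{Locid}
\DeclareMathOperator{\Stable}{Stable}
\DeclareMathOperator{\StMod}{StMod}
\DeclareMathOperator{\Syn}{Syn}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\coind}{coind}
\DeclareMathOperator*{\colim}{colim}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
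\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\title{Stratification of Stable Categories of $E(n)_*E(n)$-Comodules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all localizing tensor ideals of Hovey's stable category of $E(n)_*E(n)$-comodules, at every height $n$ and every prime $p$. The category is stratified by a Balmer spectrum with $n+1+\lfloor n/(p-1)\rfloor$ points, and it satisfies the telescope conjecture. The main step is an extension of the Benson--Iyengar--Krause stratification theorem from finite groups to compact $p$-adic Lie groups, including those with $p$-torsion.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A rigidly-compactly generated tensor triangulated category $\mc T$ is \textbf{\textit{stratified}}, in the sense of Barthel, Heard and Sanders \cite{BHS}, when Balmer--Favi support identifies its localizing ideals with the subsets of the Balmer spectrum $\Spc(\mc T^c)$. One of the basic examples comes from chromatic homotopy theory. Fix a prime $p$, and let $E(n)$ be Johnson--Wilson theory. The following is \cite[Theorem~6.14]{HS99}.

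\begin{theorem}[Hovey--Strickland]\label{thm:HS}
The localizing subcategories of $E(n)$-local spectra correspond bijectively to the subsets of $\{0,\dots,n\}$.
\end{theorem}

The algebraic counterpart of the $E(n)$-local category is Hovey's category $\Stable(E(n)_*E(n))$ \cite{Hov}, whose even part consists of the ind-coherent sheaves on the stack of formal groups of height at most $n$. The graded endomorphisms of its unit form the $E_2$-page of the $E(n)$-based Adams--Novikov spectral sequence. Its chromatic structure was studied by Barthel and Heard \cite{BH}, and its generating hypothesis was recently disproved by Ma and Xu \cite{MX}.

\begin{question}\label{q:main}
What are the localizing ideals of $\Stable(E(n)_*E(n))$?
\end{question}

When $p>n+1$ the stack has finite cohomological dimension, the stable category is the ordinary derived category of comodules, and the methods used for spectra carry over; see \cite{BH,BSS}. When $p\le n+1$ these methods break down. There are then non-nilpotent classes of positive cohomological degree, such as $\alpha_1$ at $p=2$, which no algebraic Morava $K$-theory detects. To our knowledge the question has remained open in this range, which for a fixed prime contains all but finitely many heights. We answer it in general (Proposition~\ref{prop:spectrum} and Theorem~\ref{thm:main}):

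\begin{theorem}
For every prime $p$ and every $n\ge0$, the category $\Stable(E(n)_*E(n))$ is stratified. Its Balmer spectrum consists of a point $\mc P_h$ for each $0\le h\le n$, and a point $\mc Q_h$ for each $1\le h\le n$ divisible by $p-1$. The specialization relation is generated by
\[
\mc P_h\rightsquigarrow\mc P_{h+1},\qquad
\mc Q_h\rightsquigarrow\mc Q_{h+p-1},\qquad
\mc Q_h\rightsquigarrow\mc P_h .
\]
\end{theorem}

For instance, at $p=3$ and $n=5$ the spectrum is
\[
\begin{tikzcd}[column sep=small]
\mc P_0\ar[r]&\mc P_1\ar[r]&\mc P_2\ar[r]&\mc P_3\ar[r]&\mc P_4\ar[r]&\mc P_5\\
&&\mc Q_2\ar[u]\ar[rr]&&\mc Q_4\ar[u]
\end{tikzcd}
\]
The general theory of stratification then gives the following (Corollary~\ref{cor:telescope}):

\begin{theorem}
The category $\Stable(E(n)_*E(n))$ has exactly $2^{\,n+1+\lfloor n/(p-1)\rfloor}$ localizing ideals. All of them are Bousfield classes, and the smashing ones are generated by compact objects.
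\end{theorem}

The proof divides the stack according to height. Over $\overline{\FF}_p$, the locus of height $h\ge1$ is the classifying stack of the Morava stabilizer group $\bS_h$. This is a compact $p$-adic Lie group, and it has $p$-torsion exactly when $p-1$ divides $h$. A descent criterion (\S\ref{sec:support}) reduces the problem to representations of these groups (\S\ref{sec:comodules}).

For a finite group $G$ and a field $k$ of characteristic $p$, Benson, Iyengar and Krause \cite{BIK} proved that the homotopy category $K(\mathrm{Inj}\,kG)$ of injective representations is stratified. This can fail for profinite groups, for example for an infinite product of copies of $\ZZ/p$; see \cite[Example~6.10]{BG} and \cite[\S3]{Xu}. For a pro-$p$ $p$-adic Lie group, Heyer and Schneider proved that the derived category of smooth representations has no nonzero proper localizing subcategory; see \cite[Theorem~5.1]{Xu}. That result concerns the closed point of the spectrum, whereas we also need the points which come from $p$-torsion. In \S\ref{sec:groups} we treat all of the points (Theorem~\ref{thm:groups}):

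\begin{theorem}\label{thm:introgroups}
Let $G$ be a profinite group of finite virtual $p$-cohomological dimension with finitely many conjugacy classes of elementary abelian $p$-subgroups, for example a compact $p$-adic Lie group. Let $k$ be a field of characteristic $p$. Then the homotopy category of injective discrete $kG$-modules is stratified. Its localizing ideals correspond to the subsets of the homogeneous spectrum of $H^*(G,k)$.
\end{theorem}

In \S\ref{sec:primes} we show that the primes supplied by the groups $\bS_h$ stay distinct in the category of comodules, and we find the specializations among them. The main theorem is assembled in \S\ref{sec:main}.

The classification also applies to the part of $\Stable(BP_*BP)$ of height at most $n$, and to the corresponding part of Pstr\k{a}gowski's $BP$-synthetic spectra (Corollary~\ref{cor:BP} and Theorem~\ref{thm:synthetic}). After $p$-completion, the even variants of these two categories model the special fibre of cellular motivic homotopy theory over $\mathbb C$ and that theory itself \cite{GWX,Pst}. We make no claim about infinite height.

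\section{Support and Descent of Stratification}\label{sec:support}

All large tt-categories below are rigidly-compactly generated and come from presentably symmetric monoidal stable $\infty$-categories. In particular, localizing subcategories are closed under all colimits. We write $\Locid(-)$ for the localizing ideal generated by a class of objects. Following \cite{Bal}, a prime $\mc P$ specializes to $\mc P'$, written $\mc P\rightsquigarrow\mc P'$, when $\mc P'\subseteq\mc P$.

\begin{definition}[Balmer--Favi]
Assume that $\Spc(\mc T^c)$ is noetherian, and let $g(\mc P)$ be the tensor idempotent attached to a prime $\mc P$ in \cite{BF}. The support of an object $t$ is
\[
\Supp(t)=\{\mc P: t\otimes g(\mc P)\neq0\}.
\]
\end{definition}

We use the following results from \cite[Theorems~3.22, 4.1, 8.8 and 9.11]{BHS}.

\begin{theorem}[Barthel--Heard--Sanders]\label{thm:BHS}
Assume that $\Spc(\mc T^c)$ is noetherian. Then $\mc T$ is stratified if and only if each $\Locid(g(\mc P))$ is a minimal nonzero localizing ideal. When this holds:
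\begin{enumerate}
\item[(a)] $t\in\Locid(t')$ if and only if $\Supp(t)\subseteq\Supp(t')$;
\item[(b)] every localizing ideal is a Bousfield class;
\item[(c)] every smashing ideal is generated by compact objects.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:geometric}
A \textbf{geometric functor} $f^*:\mc T\to\mc S$ is a tt-functor preserving coproducts. Its right adjoint $f_*$ preserves coproducts and satisfies the projection formula $f_*(s\otimes f^*t)\simeq f_*s\otimes t$ \cite{BDS}. Let $\varphi:\Spc(\mc S^c)\to\Spc(\mc T^c)$ be the induced map. If both spectra are noetherian, then \cite[Proposition~5.11]{BS} gives
\begin{equation}\label{eq:basechange}
\Supp(f^*g(\mc P))=\varphi^{-1}(\{\mc P\}).
\end{equation}
\end{remark}

\begin{lemma}\label{lem:push}
Let $f^*:\mc T\to\mc S$ be a geometric functor.
\begin{enumerate}
\item[(a)] For a localizing ideal $\mc L\subseteq\mc T$ we have $f_*(\Locid(f^*\mc L))\subseteq\mc L$.
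\item[(b)] If both spectra are noetherian and $\mc T$ is stratified, then $\Supp(f^*t)=\varphi^{-1}(\Supp(t))$ for all $t\in\mc T$.
\end{enumerate}
\end{lemma}

\begin{proof}
The objects $s$ such that $f_*(s\otimes u)\in\mc L$ for all $u\in\mc S$ form a localizing ideal. It contains $f^*\mc L$ by the projection formula, which proves (a). In (b), the object $t$ generates the same localizing ideal as the $g(\mc P)$ with $\mc P\in\Supp(t)$. This remains true after applying $f^*$, so the claim follows from \eqref{eq:basechange}.
\end{proof}

The next criterion is a variant of known descent results \cite[\S17]{BCHS23}, \cite{BHSZ}. Its use of the projection formula is the same as in \cite[Proposition~2.14]{Rub}.

\begin{proposition}\label{prop:descent}
Let $f_i^*:\mc T\to\mc S_i$ be finitely many geometric functors, where each $\mc S_i$ is stratified and has noetherian spectrum. Write
\[
\varphi:\coprod_i\Spc(\mc S_i^c)\to\Spc(\mc T^c)
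\]
for the induced map. Assume that
\begin{enumerate}
\item[(1)] $\unit\in\Locid((f_i)_*\unit:\text{ all }i)$.
\end{enumerate}
Then $\varphi$ is surjective and $\Spc(\mc T^c)$ is noetherian. Assume in addition that
\begin{enumerate}
\item[(2)] for each $t\in\mc T$, the set $\coprod_i\Supp(f_i^*t)$ is a union of fibres of $\varphi$.
\end{enumerate}
Then $\mc T$ is stratified.
\end{proposition}

\begin{proof}
If $f_i^*t=0$ for all $i$, then $t\otimes(f_i)_*\unit=0$ for all $i$, and so $t=0$ by (1). A jointly conservative family of geometric functors is jointly surjective on spectra \cite{BCHS24}. Hence $\Spc(\mc T^c)$ is a continuous image of a noetherian space, and is noetherian.

Now let $0\ne t\in\Locid(g(\mc P))$. The set $\coprod_i\Supp(f_i^*t)$ is nonempty, because some $f_i^*t$ is nonzero and $\mc S_i$ is stratified. It lies in $\varphi^{-1}(\{\mc P\})$ by \eqref{eq:basechange}, so by (2) it is this whole fibre. Thus $f_i^*t$ and $f_i^*g(\mc P)$ have the same support, and $f_i^*g(\mc P)\in\Locid(f_i^*t)$ for each $i$. Lemma~\ref{lem:push}(a) gives
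\[
g(\mc P)\otimes(f_i)_*\unit\simeq(f_i)_*f_i^*g(\mc P)\in\Locid(t).
\]
By (1) we conclude that $g(\mc P)\in\Locid(t)$. So $\Locid(g(\mc P))$ is minimal, and Theorem~\ref{thm:BHS} applies.
\end{proof}

\section{Stable Categories of Comodules}\label{sec:comodules}

In this section we introduce the categories under study, and verify condition (1) of Proposition~\ref{prop:descent} for restriction to the loci of constant height. Our references for the stack of formal groups are \cite{Goe,Nau}.

\begin{definition}
Let $\MM$ be the stack of one-dimensional commutative formal groups over $\ZZ_{(p)}$, and let $\MM_{\le n}$ be the open substack of formal groups of height at most $n$. Let $\mc T_n^c$ be the thick subcategory generated by the vector bundles in the $\infty$-category of quasi-coherent complexes on $\MM_{\le n}$. We put
\[
\mc T_n=\Ind(\mc T_n^c).
\]
The category $\mc T_\infty$ is defined in the same way from $\MM$.
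\end{definition}

\begin{remark}\label{rem:even}
Quasi-coherent sheaves on $\MM_{\le n}$ are evenly graded $E(n)_*E(n)$-comodules, and one may replace $E(n)$ by any Landweber exact theory of height $n$ \cite{HS05,Nau}. Their cohomology is computed by the cobar complex, so it commutes with filtered colimits. Hovey's stable category is the Ind-completion of the thick subcategory generated by the dualizable comodules \cite{Hov,BH}. Thus $\mc T_n$ is the even part of $\Stable(E(n)_*E(n))$, and $\mc T_\infty$ is the even part of $\Stable(BP_*BP)$.

The full category is the product of its even and odd parts, and these are exchanged by tensoring with the internal shift of the unit. It therefore has the same spectrum and the same localizing ideals as its even part. We work with the even part.
\end{remark}

\begin{definition}
Let $\omega$ be the line bundle of invariant differentials. Put $v_0=p$ and $I_h=(v_0,\dots,v_{h-1})$, with $I_0=0$. The exact sequences
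\[
0\to\OO/I_h\otimes\omega^{1-p^h}\xrightarrow{v_h}\OO/I_h\to\OO/I_{h+1}\to0
\]
show that each $\OO/I_h$ is compact. We denote by $B_h$ the colimit, formed in $\mc T_n$, of
\[
\OO/I_h\xrightarrow{v_h}\OO/I_h\otimes\omega^{p^h-1}\xrightarrow{v_h}\OO/I_h\otimes\omega^{2(p^h-1)}\to\cdots.
\]
\end{definition}

\begin{lemma}\label{lem:chromatic}
In $\mc T_n$ we have $\unit\in\Locid(B_0,\dots,B_n)$.
\end{lemma}

\begin{proof}
The cone of $\OO/I_h\to B_h$ is a colimit of cones of powers of $v_h$, so it lies in $\Locid(\OO/I_{h+1})$. Hence $\OO/I_h\in\Locid(B_h,\OO/I_{h+1})$. Since $\OO/I_{n+1}=0$ on $\MM_{\le n}$, the lemma follows by descending induction on $h$.
\end{proof}

\begin{definition}
Let $G$ be a profinite group and $k$ a field of characteristic $p$. Write $\mathrm{mod}\,kG$ for the finite-dimensional discrete representations, and set
\[
\mc S(G)=\Ind(D^b(\mathrm{mod}\,kG)),
\]
with tensor product taken over $k$. This is the homotopy category of complexes of injective discrete $kG$-modules \cite{Kra}.
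\end{definition}

\begin{remark}\label{rem:strata}
Let $k=\overline{\FF}_p$ and $1\le h\le n$. Choose a formal group $\Gamma_h$ of height $h$ over $k$. Its automorphism group $\bS_h$ is the group of units in the maximal order of the central division algebra $D_h$ over $\QQ_p$ of invariant $1/h$. The locus of height exactly $h$ is the relative spectrum of the sheaf $v_h^{-1}\OO/I_h$, and by Lazard's classification its base change to $k$ is $B\bS_h$; see \cite[\S5]{Goe}. We obtain an affine morphism
\[
j_h:B\bS_h\to\MM_{\le n},
\]
under which the direct image of the structure sheaf is $k\otimes_{\FF_p}v_h^{-1}\OO/I_h$.

The height zero locus is $B\mathbb G_m$ over $\QQ$. We let $j_0:\Spec\QQ\to\MM_{\le n}$ classify the additive group. This morphism is also affine, and the direct image of the structure sheaf is $\bigoplus_{i\in\ZZ}\omega^i\otimes\QQ$.

Put $\mc S_0=D(\QQ)$, and $\mc S_h=\mc S(\bS_h)$ for $h\ge1$. Pullback of compact objects extends to geometric functors
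\[
f_h^*:\mc T_n\to\mc S_h\qquad(0\le h\le n).
\]
\end{remark}

\begin{proposition}\label{prop:cover}
We have $\Locid((f_h)_*\unit)=\Locid(B_h)$. In particular, the functors $f_0^*,\dots,f_n^*$ satisfy condition (1) of Proposition~\ref{prop:descent}.
\end{proposition}

\begin{proof}
By Remark~\ref{rem:strata}, the sheaf $(j_h)_*\OO$ is a nonempty direct sum of twists of $v_h^{-1}\OO/I_h$. Write it accordingly as a filtered colimit of sheaves $A_\alpha$, each a finite sum of twists of $\OO/I_h$. The colimit $A$ of the same diagram in $\mc T_n$ is a nonempty coproduct of twists of $B_h$.

The maps $A_\alpha\to(j_h)_*\OO$ are adjoint to compatible maps $f_h^*A_\alpha\to\unit$, and these define a map $A\to(f_h)_*\unit$ in $\mc T_n$. For a vector bundle $V$, applying $\Hom(\Sigma^{-i}V,-)$ to it gives the canonical map
\[
\colim_\alpha H^i(\MM_{\le n},V^\vee\otimes A_\alpha)\to H^i(j_h^*V^\vee).
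\]
This is bijective, since cohomology commutes with filtered colimits of sheaves and $j_h$ is affine. The vector bundles generate $\mc T_n$, so $A\simeq(f_h)_*\unit$. The last assertion follows from Lemma~\ref{lem:chromatic}.
\end{proof}

\section{Tensor Induction and Stratification}\label{sec:groups}

In this section we prove Theorem~\ref{thm:introgroups}. Here $k$ is an arbitrary field of characteristic $p$. Elementary abelian $p$-groups are finite, and the trivial group is one of them.

\begin{hypothesis}\label{hyp}
The profinite group $G$ has
\begin{enumerate}
\item[(1)] an open normal subgroup $U$ with $\mathrm{cd}_p(U)<\infty$; and
\item[(2)] finitely many conjugacy classes of elementary abelian $p$-subgroups.
\end{enumerate}
We let $\mc E$ be a set of representatives of these classes.
\end{hypothesis}

\begin{remark}
A compact $p$-adic Lie group satisfies (1) by Lazard \cite{Laz}. It satisfies (2) by \cite[Theorem~4.23]{DDMS}, applied to a Sylow pro-$p$ subgroup. Note that the group $U$ in (1) has no element of order $p$.
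\end{remark}

\begin{remark}\label{rem:modules}
Discrete $kG$-modules form the category $\Ind(\mathrm{mod}\,kG)$. Hence there is a symmetric monoidal functor from discrete modules to $\mc S(G)$ which preserves filtered colimits, and we omit it from the notation. It takes short exact sequences to exact triangles, because each short exact sequence is a filtered union of finite-dimensional ones. For a finite-dimensional module $M$ and any module $N$ we have
\[
\Hom_{\mc S(G)}(M,\Sigma^iN)=H^i(G,M^\vee\otimes N).
\]

For a profinite $G$-set $X$, let $C(X)$ be the module of locally constant functions $X\to k$. For a closed subgroup $H$, let $\coind_H$ be the right adjoint of $\res_H:\mc S(G)\to\mc S(H)$. Evaluation at the identity coset gives a map $C(G/H)\to\coind_H\unit$. It is an isomorphism by the displayed formula and Shapiro's lemma.
\end{remark}

\begin{lemma}\label{lem:orbits}
Assume Hypothesis~\ref{hyp}, and let $X$ be a profinite $G$-set all of whose stabilizers are elementary abelian $p$-groups. Then
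\[
C(X)\in\Locid(C(G/E):E\in\mc E).
\]
\end{lemma}

\begin{proof}
Suppose first that all stabilizers are conjugate to one $E\in\mc E$. Every point of $X^E$ then has stabilizer exactly $E$, and $W=N_G(E)/E$ acts freely on $X^E$. A free action of a profinite group on a profinite space has a continuous section \cite[Lemma~5.6.5]{RZ}. Choose such a section $\sigma:X^E/W\to X^E$, and consider
\[
G/E\times X^E/W\to X,\qquad(gE,a)\mapsto g\sigma(a).
\]
This map is continuous and surjective. It is also injective, since an element of $G$ carrying one point of $X^E$ to another must normalize $E$. So it is a homeomorphism, and $C(X)$ is a direct sum of copies of $C(G/E)$.

In general, let $X_r$ be the set of points whose stabilizer has rank at least $r$. It is the union of the compact sets $G\cdot X^E$ over the finitely many $E\in\mc E$ of rank $r$. Thus $X_r$ is closed, and it is empty for large $r$. The difference $X_r\setminus X_{r+1}$ is the disjoint union of the finitely many relatively closed subsets
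\[
X_{(E)}=G\cdot X^E\setminus X_{r+1}.
\]
It follows that $C(X)$ has a finite filtration whose subquotients are the modules $C_c(X_{(E)})$ of compactly supported locally constant functions. Each of these is the filtered colimit, under extension by zero, of the modules $C(Z)$ for the compact open $G$-stable subsets $Z\subseteq X_{(E)}$. The first paragraph applies to each $Z$.
\end{proof}

The next proof uses Serre's product construction for groups of finite virtual dimension \cite{Ser}, in the form of tensor induction of complexes. For related resolutions over profinite groups, see Symonds \cite{Sym}.

\begin{lemma}\label{lem:serre}
Assume Hypothesis~\ref{hyp}(1). There is a profinite $G$-set $Y$ on which $U$ acts freely and such that $\unit\in\Locid(C(Y))$.
\end{lemma}

\begin{proof}
Let $d=\mathrm{cd}_p(U)$. For every finite-dimensional $kU$-module $M$ we have $\mathrm{Ext}^{d+1}(M,k)=H^{d+1}(U,M^\vee)=0$. Therefore $k$ has a resolution $J=(J^0\to\dots\to J^d)$ by injective discrete $kU$-modules.

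Let $m=[G:U]$. Coset representatives $g_1,\dots,g_m$ determine a continuous embedding $G\to U\wr\Sigma_m$, which sends $u\in U$ to $(g_i^{-1}ug_i)_i\in U^m$. The wreath product acts on $Y=U^m$ by left translations and permutations, and the resulting action of $U$ on $Y$ is free. The wreath product also acts on the complex $J^{\otimes m}$, with the Koszul signs. By the K\"unneth theorem, $J^{\otimes m}$ is a bounded resolution of the trivial module by discrete $kG$-modules.

Each $J^i$ is injective, so the inclusion $J^i\to C(U)\otimes J^i$, $x\mapsto1\otimes x$, splits. Thus $J$ is a retract of $C(U)\otimes J$ as a graded $kU$-module, where $C(U)$ is placed in degree zero. The $m$-th tensor powers of the inclusion and of the retraction are equivariant for the wreath product. Hence, as a graded $kG$-module, $J^{\otimes m}$ is a retract of
\[
(C(U)\otimes J)^{\otimes m}\cong C(Y)\otimes J^{\otimes m}.
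\]
So every term of the bounded resolution $J^{\otimes m}$ lies in $\Locid(C(Y))$, and therefore $k$ does too.
\end{proof}

\begin{proposition}\label{prop:chouinard}
Under Hypothesis~\ref{hyp} we have
\[
\unit\in\Locid(\coind_E\unit:E\in\mc E).
\]
\end{proposition}

\begin{proof}
Let $F=G/U$. By Carlson's theorem \cite{Car}, the trivial $kF$-module is a summand of a module having a finite filtration whose subquotients are induced from elementary abelian $p$-subgroups $A\le F$. A module $M$ induced from $A$ is a retract of $C(F/A)\otimes M$. After inflation to $G$ we find that the modules $C(F/A)$ generate $\mc S(G)$ as a localizing ideal.

Combining this with Lemma~\ref{lem:serre}, we see that the modules
\[
C(Y)\otimes C(F/A)=C(Y\times F/A)
\]
also generate. The stabilizer of a point of $Y\times F/A$ meets $U$ trivially, and its image in $F$ lies in a conjugate of $A$. It is therefore an elementary abelian $p$-group. Now apply Lemma~\ref{lem:orbits} and Remark~\ref{rem:modules}.
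\end{proof}

\begin{remark}\label{rem:quillen}
For every profinite group $G$, the comparison map identifies $\Spc(\mc S(G)^c)$ with $\mc V_G=\Spec^hH^*(G,k)$, naturally in $G$ \cite{Gal}. For finite $G$ this space is noetherian and $\mc S(G)$ is stratified. The latter is the theorem of \cite{BIK}; see \cite[\S7]{BHS} for its translation into the present language.

By a \emph{pair} in $G$ we mean an elementary abelian $p$-subgroup $E$ together with a point $\mathfrak q\in\mc V_E$. It is \emph{primitive} if $\mathfrak q$ is not in the image of $\mc V_{E_0}$ for any proper subgroup $E_0<E$. Quillen's stratification theorem \cite{Qui} (see also \cite[\S9]{BIK}) implies that in a finite group $G$, two primitive pairs with the same image in $\mc V_G$ are conjugate.
\end{remark}

\begin{lemma}\label{lem:conjugate}
Under Hypothesis~\ref{hyp}, two primitive pairs $(E,\mathfrak q)$ and $(E',\mathfrak q')$ with the same image in $\mc V_G$ are conjugate in $G$.
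\end{lemma}

\begin{proof}
Let $N\le U$ be open and normal in $G$. Both $E$ and $E'$ embed in $G/N$, and the two pairs have the same image in $\mc V_{G/N}$. So the set $Z_N$ of elements of $G$ which conjugate the first pair to the second in $G/N$ is nonempty. It is closed, and $Z_{N'}\subseteq Z_N$ when $N'\le N$. By compactness some $g$ lies in every $Z_N$. Then $gEg^{-1}N=E'N$ for all $N$, so $gEg^{-1}=E'$. Conjugation by $g$ carries $\mathfrak q$ to $\mathfrak q'$, as can be checked in any one quotient $G/N$.
\end{proof}

\begin{theorem}\label{thm:groups}
Under Hypothesis~\ref{hyp}, the space $\mc V_G$ is noetherian, each of its points is the image of a primitive pair, and $\mc S(G)$ is stratified.
\end{theorem}

\begin{proof}
We apply Proposition~\ref{prop:descent} to the functors $\res_E$ for $E\in\mc E$. Condition (1) is Proposition~\ref{prop:chouinard}. Since every pair is the image of a primitive pair in a subgroup, this gives the first two assertions.

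For condition (2), fix $t\in\mc S(G)$, and say that a pair $(E,\mathfrak q)$ \emph{detects} $t$ if $\mathfrak q\in\Supp(\res_Et)$. This property is invariant under conjugation. If $E_0\le E$ and $\mathfrak q_0\in\mc V_{E_0}$ maps to $\mathfrak q$, then $(E,\mathfrak q)$ detects $t$ if and only if $(E_0,\mathfrak q_0)$ does, by Lemma~\ref{lem:push}(b). Two pairs with the same image in $\mc V_G$ come from conjugate primitive pairs, by Lemma~\ref{lem:conjugate}. So one of them detects $t$ if and only if the other does, which is condition (2).
\end{proof}

\section{The Primes of Each Height}\label{sec:primes}

In this section we return to $k=\overline{\FF}_p$ and compute $\Spc(\mc T_n^c)$. We begin with a standard fact about stabilizer groups.

\begin{lemma}\label{lem:torsion}
Let $h\ge1$. If $p-1$ does not divide $h$, then $\bS_h$ has no element of order $p$. If $p-1$ divides $h$, then its nontrivial elementary abelian $p$-subgroups have order $p$ and form a single conjugacy class.
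\end{lemma}

\begin{proof}
A finite abelian subgroup of $D_h^\times$ lies in a subfield, and so is cyclic. The field $L=\QQ_p(\zeta_p)$ embeds in $D_h$ exactly when its degree $p-1$ divides $h$. Elements of finite order have valuation zero, so they lie in $\bS_h$.

Suppose that $L\subseteq D_h$. By Skolem--Noether, all subgroups of order $p$ are conjugate in $D_h^\times$. The centralizer $D'$ of $L$ is a central division algebra over $L$ of degree $h/(p-1)$. Normalize the valuation by $v(p)=1$. Since $L$ is totally ramified, the value group of $D'$ is $\frac1h\ZZ$, which is also the value group of $D_h$. Hence $D_h^\times=\bS_h\cdot D'^\times$, and the conjugating element can be chosen in $\bS_h$.
\end{proof}

\begin{definition}\label{def:primes}
For $0\le h\le n$, let $\mc P_h\in\Spc(\mc T_n^c)$ be the kernel on compact objects of the fibre functor
\[
\mc T_n\xrightarrow{f_h^*}\mc S(\bS_h)\to D(k),
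\]
which is to be read as $f_0^*$ when $h=0$. If $h\ge1$ and $p-1$ divides $h$, choose $C\le\bS_h$ of order $p$. Let $\mc Q_h$ be the kernel on compact objects of
\[
\mc T_n\xrightarrow{f_h^*}\mc S(\bS_h)\to\mc S(C)\to\StMod(kC).
\]
Thus $x\in\mc Q_h$ if and only if the fibre of $x$ at $\Gamma_h$ is a perfect complex over $kC$. We call the displayed functors the \emph{residue functors}, and we call $h$ the \emph{height} of $\mc P_h$ and of $\mc Q_h$.
\end{definition}

\begin{remark}\label{rem:independent}
We may compute $\mc P_h$ using any formal group of height $h$ over any field. Likewise, we may compute $\mc Q_h$ using any such formal group together with any group of automorphisms of order $p$. Indeed, by Lazard's classification and Lemma~\ref{lem:torsion}, two choices become isomorphic over a common algebraically closed extension field. Being zero and being perfect are both unaffected by field extension.
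\end{remark}

\begin{remark}\label{rem:surjective}
By Theorem~\ref{thm:groups}, each $\mc S_h$ is stratified and has noetherian spectrum. By Lemma~\ref{lem:torsion}, the group $\bS_h$ has at most two conjugacy classes of primitive pairs. One is given by the trivial group. The other exists when $p-1$ divides $h$, and is given by the generic point of $\mc V_C$. Their images in $\Spc(\mc T_n^c)$ are $\mc P_h$ and $\mc Q_h$. By Propositions~\ref{prop:descent} and \ref{prop:cover}, the map
\[
\varphi:\coprod_{h=0}^n\Spc(\mc S_h^c)\to\Spc(\mc T_n^c)
\]
is surjective. So every prime of $\mc T_n^c$ occurs in Definition~\ref{def:primes}, and $\varphi$ will be bijective once we know that these primes are distinct.
\end{remark}

\begin{lemma}\label{lem:height}
A prime of height $h$ lies in $\supp(\OO/I_m)$ if and only if $m\le h$.
\end{lemma}

\begin{proof}
The sets $\supp(\OO/I_m)$ decrease as $m$ increases. We have $f_h^*(\OO/I_{h+1})=0$, because $j_h$ misses the locus of height greater than $h$. On the other hand, $\unit$ is a retract of $f_h^*(f_h)_*\unit$, and $(f_h)_*\unit\in\Locid(\OO/I_h)$ by Proposition~\ref{prop:cover}. So $f_h^*(\OO/I_h)$ generates $\mc S_h$ as a localizing ideal, and has full support.
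\end{proof}

To separate $\mc P_h$ from $\mc Q_h$ we use the Steinberg representation. This is in the spirit of the constructions of finite complexes by Mitchell and Smith; see \cite[Appendix~C]{Rav}.

\begin{lemma}\label{lem:steinberg}
There is a vector bundle $V$ on $\MM$ whose restriction to $\MM_{\le n}$ belongs to every $\mc Q_h$ and to no $\mc P_h$.
\end{lemma}

\begin{proof}
Let $\mc I$ be the ideal of the zero section of the universal formal group. Then $W_m=\mc I/\mc I^{m+1}$ is a vector bundle of rank $m$ on $\MM$. A nontrivial automorphism of $\Gamma_h$ acts nontrivially on the fibre of $W_m$ for all large $m$. Choose $m\ge2$ so that this holds for a generator $\zeta$ of each of the finitely many groups $C$ in Definition~\ref{def:primes}.

Let $V$ be the vector bundle associated with $W_m$ and with the integral dual Weyl module of $GL_m$ of highest weight $(p-1)\cdot(m-1,\dots,1,0)$. It has positive rank, so it belongs to no $\mc P_h$. Over $k$, this representation restricts to the first Steinberg module of $SL_m$ \cite[II.3.18--3.19]{Jan}, which is projective over the finite group $SL_m(\FF_p)$ \cite[Chapter~9]{Hum}.

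The element $\zeta$ acts on the fibre of $W_m$ by a unipotent matrix of order $p$. This matrix is conjugate in $GL_m(k)$ to its Jordan form, which lies in $SL_m(\FF_p)$. So the fibre of $V$ at $\Gamma_h$ is a projective $kC$-module, and $V\in\mc Q_h$.
\end{proof}

\begin{proposition}\label{prop:spectrum}
The primes of Definition~\ref{def:primes} are distinct, and $\varphi$ is a bijection. The specializations in $\Spc(\mc T_n^c)$ are exactly
\[
\mc P_h\rightsquigarrow\mc P_{h'},\qquad
\mc Q_h\rightsquigarrow\mc P_{h'},\qquad
\mc Q_h\rightsquigarrow\mc Q_{h'}\qquad(h\le h'),
\]
whenever these primes are defined.
\end{proposition}

\begin{proof}
Lemmas~\ref{lem:height} and \ref{lem:steinberg} show that the primes are distinct, so $\varphi$ is bijective by Remark~\ref{rem:surjective}. Since supports of compact objects are closed, the same lemmas show that a specialization cannot lower the height and cannot go from a $\mc P_h$ to a $\mc Q_{h'}$. It remains to produce the listed specializations. The inclusion $\mc P_h\subseteq\mc Q_h$ is immediate from the definition.

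Let $h<n$. The Lubin--Tate deformation of $\Gamma_{h+1}$, reduced modulo $I_h$, is a formal group over a discrete valuation ring $R$ whose generic fibre has height $h$. If $x\in\mc P_{h+1}$, then its pullback to $R$ is a perfect complex with zero special fibre. That complex vanishes by Nakayama's lemma, so $x\in\mc P_h$ by Remark~\ref{rem:independent}.

Finally let $h=r(p-1)$, with $r\ge1$ and $h+p-1\le n$. Put $\Lambda=\ZZ_p[\zeta_p]$ and $\pi=\zeta_p-1$. Take the universal deformation of a formal $\Lambda$-module of height $r+1$ over $k$, with its usual parameters $u_1,\dots,u_r$ \cite[\S4]{Dri}, and reduce it modulo $(\pi,u_1,\dots,u_{r-1})$. We get a formal $\Lambda$-module over $R=k[[u_r]]$. Its underlying formal group has generic height $h$ and special height $h+p-1$. The group $C=\langle\zeta_p\rangle$ acts faithfully on both fibres, because the endomorphism $[\pi]$ is nonzero on each.

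An object $x\in\mc T_n^c$ pulls back to a complex $y$ of $RC$-modules which is perfect over $R$. The Tate cohomology groups $\widehat H^i(C,y\otimes_Ry^\vee)$ are finitely generated $R$-modules. If $x\in\mc Q_{h+p-1}$, then the special fibre of $y$ is perfect over $kC$, so $u_r$ acts invertibly on these groups. By Nakayama's lemma they vanish. After inverting $u_r$, the group in degree zero is the stable endomorphism ring of the generic fibre of $y$. So this fibre is perfect over the group algebra, and $x\in\mc Q_h$ by Remark~\ref{rem:independent}.
\end{proof}

\section{Stratification of Comodules}\label{sec:main}

We can now answer Question~\ref{q:main}.

\begin{theorem}[Stratification]\label{thm:main}
For all $p$ and $n$, the categories $\mc T_n$ and $\Stable(E(n)_*E(n))$ are stratified. For $t,t'\in\mc T_n$, we have $t\in\Locid(t')$ if and only if every residue functor which annihilates $t'$ also annihilates $t$.
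\end{theorem}

\begin{proof}
Apply Proposition~\ref{prop:descent} to $f_0^*,\dots,f_n^*$. Their targets are stratified and have noetherian spectra by Theorem~\ref{thm:groups}, the case of $D(\QQ)$ being clear. Condition (1) is Proposition~\ref{prop:cover}. Condition (2) holds because $\varphi$ is injective, by Proposition~\ref{prop:spectrum}. So $\mc T_n$ is stratified, and so is the full category by Remark~\ref{rem:even}.

The target of each residue functor has a one-point spectrum. By Lemma~\ref{lem:push}(b), a prime therefore lies in $\Supp(t)$ exactly when its residue functor does not annihilate $t$. The last assertion follows from Theorem~\ref{thm:BHS}(a).
\end{proof}

Together with Theorem~\ref{thm:BHS} and Proposition~\ref{prop:spectrum}, this gives:

\begin{corollary}\label{cor:telescope}
The localizing ideals of $\Stable(E(n)_*E(n))$ form a Boolean algebra with $n+1+\lfloor n/(p-1)\rfloor$ atoms. Each of them is a Bousfield class, and each smashing ideal is generated by compact objects.
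\end{corollary}

\begin{corollary}\label{cor:BP}
The localizing ideals of $\Stable(BP_*BP)$ which contain $BP_*/I_{n+1}$ correspond bijectively to the subsets of $\Spc(\mc T_n^c)$.
\end{corollary}

\begin{proof}
These ideals correspond to the localizing ideals of the finite localization $\mc T_n'=\mc T_\infty/\Locid(\OO/I_{n+1})$. For $h\le n$, the pullback $\mc T_\infty\to\mc S_h$ annihilates $\OO/I_{n+1}$, so it factors through a geometric functor $\mc T_n'\to\mc S_h$. The right adjoint of the latter is the right adjoint $\mc S_h\to\mc T_\infty$ followed by the quotient functor.

The computation of $(f_h)_*\unit$ in Proposition~\ref{prop:cover} is valid in $\mc T_\infty$. The proof of Lemma~\ref{lem:chromatic} is valid in $\mc T_n'$, where $\OO/I_{n+1}=0$. This gives condition (1) of Proposition~\ref{prop:descent} for $\mc T_n'$. The objects $\OO/I_m$ and $V$ are defined on $\MM$ and separate the points of $\coprod_h\Spc(\mc S_h^c)$. So this set maps injectively to the spectrum of $\mc T_n'$, and Proposition~\ref{prop:descent} completes the proof.
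\end{proof}

We finish by passing from comodules to synthetic spectra.

\begin{remark}\label{rem:synthetic}
Let $\Syn$ be the category of $BP$-synthetic spectra. We use the following facts from \cite[\S4]{Pst}.
\begin{enumerate}
\item[(1)] The category $\Syn$ is rigidly-compactly generated, and it has a t-structure compatible with the tensor product.
\item[(2)] There are an invertible object $\nu S^{-1}$ and a map $\tau:\Sigma\nu S^{-1}\to\unit$. The cofibre $C\tau$ is the $0$-truncation of $\unit$, and hence a commutative algebra. The object $C\tau\otimes\nu S^{-1}$ lies in the heart.
\item[(3)] Inverting $\tau$ gives the tensor category of spectra.
\item[(4)] The category of $C\tau$-modules embeds in $\Stable(BP_*BP)$ by a fully faithful, colimit-preserving monoidal functor whose image contains all internal shifts of the unit.
\end{enumerate}
The internal shifts of the unit generate $\Stable(BP_*BP)$ \cite[\S6]{Hov}, so the functor in (4) is an equivalence.
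\end{remark}

\begin{theorem}\label{thm:synthetic}
Consider the localizing ideals of $\Syn$ which contain the $C\tau$-module $BP_*/I_{n+1}$ and all $E(n)$-acyclic spectra, the latter regarded as $\tau$-invertible objects. They correspond bijectively to the subsets of
\[
\Spc(\mc T_n^c)\sqcup\{0,\dots,n\}.
\]
In particular, there are $2^{\,2n+2+\lfloor n/(p-1)\rfloor}$ of them.
\end{theorem}

\begin{proof}
Inverting $\tau$ is the finite localization away from $C\tau$. Tensoring with its idempotent triangle shows that a localizing ideal of $\Syn$ amounts to a localizing subcategory of spectra together with a localizing ideal $\mc L\subseteq\Locid(C\tau)$. Let $f^*=C\tau\otimes-$ be the functor to $C\tau$-modules. We claim that
\[
\mc L\mapsto\Locid(f^*\mc L)\qquad\text{and}\qquad\mc N\mapsto\Locid(f_*\mc N)
\]
are inverse bijections between such ideals $\mc L$ and the localizing ideals $\mc N$ of $C\tau$-modules.

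By Lemma~\ref{lem:push}(a), the class $f_*(\Locid(f^*\mc L))$ lies in $\mc L$. It contains $C\tau\otimes\mc L$, which generates $\mc L$ because $\mc L\subseteq\Locid(C\tau)$. So the first composite is the identity.

For the second, it suffices to show that $\Locid(f^*f_*s)=\Locid(s)$ for every $C\tau$-module $s$. The bar resolution expresses $s$ as a colimit of the modules $f^*(C\tau^{\otimes j}\otimes f_*s)$, so $s\in\Locid(f^*f_*s)$. Conversely, let $R=C\tau\otimes C\tau$. By Remark~\ref{rem:synthetic}(2), the multiplication $R\to C\tau$ is the $0$-truncation of $R$, and its fibre $\Sigma^2C\tau\otimes\nu S^{-1}$ lies in a shift of the heart. As an $R$-module, this fibre is therefore restricted along the multiplication from a $C\tau$-module $M$. We obtain an exact triangle of $C\tau$-modules
\[
M\otimes_{C\tau}s\to R\otimes_{C\tau}s\to s,
\]
whose middle term is $f^*f_*s$. Hence $f^*f_*s\in\Locid(s)$, which proves the claim.

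Under this bijection, $s\in\mc N$ if and only if $f_*s\in\mc L$. The theorem now follows from Corollary~\ref{cor:BP} and Theorem~\ref{thm:HS}.
\end{proof}

\end{document}
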